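\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\title[The singular set of $k$-Hessian solutions and its H\"older strata]
{Optimal Hausdorff Bounds for the Singular Set of $k$-Hessian Solutions and Its H\"older Strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

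\begin{document}

\begin{abstract}
Let $3\le k\le n$, and let $u$ be an admissible viscosity solution of $\sigma_k(D^2u)=1$, not assumed to be convex. We show that the singular points at which $u$ is pointwise $C^{1,\alpha}$ form a null set for $\cH^{n-\kappa(\alpha)}$, where
\[
\kappa(\alpha)=\max\Bigl\{\frac{1+5\alpha}{1+3\alpha},\ 1+\alpha\Bigr\}.
\]
The exponent is optimal for every $0\le\alpha\le1-2/k$, which is the whole range in which singular $C^{1,\alpha}$ solutions exist. The case $\alpha=0$ concerns the entire singular set, and there we find the exact gauge. For a subpolynomial weight $\psi$, all singular sets are null for the gauge $r^{n-1}\psi(r)$ if and only if $\int_0\psi(r)^{-1/2}\,dr/r=\infty$. A different integral test, also optimal, governs the volume of tubular neighborhoods. The proofs combine a logarithmic energy estimate for the gap between two solutions with a monotonicity formula and a flatness lemma for $3$-admissible functions.
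\end{abstract}

\maketitle

\section{Introduction}

Write $\sigma_k(M)$ for the $k$th elementary symmetric function of the eigenvalues of a symmetric $n\times n$ matrix $M$, and let $\Gamma_k=\{M:\sigma_1(M),\dots,\sigma_k(M)>0\}$. By a \emph{solution} we mean a continuous viscosity solution, on the branch determined by $\Gamma_k$, of
\begin{equation}\label{eq:main}
\sigma_k(D^2u)=1\qquad\text{in an open set }\Omega\subset\R^n.
\end{equation}
Its singular set $\Sing(u)$ consists of the points having no neighborhood in which $u$ is $C^2$.

For $k=2$ this set is empty, by a recent theorem of Li and Wu \cite{LW}. For $k\ge3$ there are the singular solutions of Pogorelov and Urbas \cite{Urb90}. Mooney \cite{Moo15a} proved that $\cH^{n-1}(\Sing(u))=0$ when $k=n$, and that the exponent $n-1$ cannot be lowered. In \cite{Moo15b} he improved his estimates by a small power of a logarithm, and showed by an example of dimension $n-1$ that a large power is impossible. For general $k$, Fan \cite{Fan} showed that the singular set is Lebesgue null. Hu \cite[Theorem~1.1]{Hu} obtained $\cH^{n-1}(\Sing(u))=0$ for convex solutions, and left a Minkowski-content bound open. Lyu \cite{Lyu} then proved $W^{2,1}$ regularity without convexity. He also showed that solutions of class $C^{1,\alpha}$ with $\alpha>1-2/k$ are smooth; see \cite{JLZ} for a refinement and \cite{Urb88} for $k=n$.

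These results leave two questions about the size of the singular set. Solutions are locally Lipschitz and may be singular in dimension $n-1$, while above the threshold $1-2/k$ they are not singular at all. What is the largest dimension in between? And how large can the full singular set be, on a scale finer than powers of the radius? We answer both questions, with no convexity assumption.

For $0\le\alpha\le1$, define the H\"older stratum
\[
\Sing_\alpha(u):=\bigl\{x\in\Sing(u):\ u(y)-\ell(y)=O(|y-x|^{1+\alpha})\text{ as }y\to x,\text{ for some affine }\ell\bigr\}.
\]
Thus $\Sing_0(u)=\Sing(u)$ always, and $\Sing_\alpha(u)=\Sing(u)$ if $u\in C^{1,\alpha}_{\rm loc}$. Put
\begin{equation}\label{eq:kappa}
\kappa(\alpha):=
\begin{cases}
\dfrac{1+5\alpha}{1+3\alpha},&0\le\alpha\le1/3,\\[2mm]
1+\alpha,&1/3\le\alpha\le1.
\end{cases}
\end{equation}

\begin{theorem}[Sharp partial regularity on the H\"older strata]\label{thm:main}
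Let $3\le k\le n$.
\begin{enumerate}
\item Every solution of \eqref{eq:main} satisfies
\[
\cH^{n-\kappa(\alpha)}\bigl(\Sing_\alpha(u)\bigr)=0\qquad\text{for all }0\le\alpha\le1.
\]
\item If $0<\alpha\le1-2/k$ and $\eps>0$, there is a convex solution $u\in C^{1,\alpha}_{\rm loc}(B_1)$ with
\[
\dim_{\cH}\Sing(u)\ge n-\kappa(\alpha)-\eps.
\]
\end{enumerate}
\end{theorem}

The case $\alpha=0$ of (i) is Hu's theorem with the convexity hypothesis removed. For $0<\alpha\le1-2/k$, the supremum of $\dim_{\cH}\Sing(u)$ over all $C^{1,\alpha}$ solutions equals $n-\kappa(\alpha)$. It decreases from $n-1$ to $n-2+2/k$, and beyond the threshold the singular set disappears. To our knowledge this formula is new even for the Monge--Amp\`ere equation. The closest results of this kind, due to Collins and Mooney \cite{CM}, bound the dimension of a single contact set under Sobolev hypotheses.

\subsection{The exact size of the full singular set}

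A \emph{weight} is a continuous nonincreasing function $\psi\ge1$ on an interval $(0,r_0]$ such that $r^{n-1}\psi(r)$ is nondecreasing and $r^\eps\psi(r)\to0$ as $r\to0$, for every $\eps>0$. Let $\cH^{n-1,\psi}$ be the Hausdorff measure with gauge $r^{n-1}\psi(r)$.

\begin{theorem}[Integral test for Hausdorff measures]\label{thm:gauge}
Let $3\le k\le n$ and let $\psi$ be a weight. If
\begin{equation}\label{eq:test}
\int_0\frac{dr}{r\sqrt{\psi(r)}}=\infty,
\end{equation}
then $\cH^{n-1,\psi}(\Sing(u))=0$ for every solution of \eqref{eq:main}. If the integral converges, then $\cH^{n-1,\psi}(\Sing(u))>0$ for some convex solution in $B_1$.
\end{theorem}

For example, all singular sets are null for the gauge $r^{n-1}|\log r|^2(\log|\log r|)^a$ exactly when $a\le2$. Next, let $\cN_r(E)$ denote the open $r$-neighborhood of a set $E$.

\begin{theorem}[Integral test for tubular neighborhoods]\label{thm:tube}
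Let $3\le k\le n$. For every solution of \eqref{eq:main} and every compact $K\subset\Omega$,
\[
\int_0^{1/2}\frac{|\cN_r(\Sing(u)\cap K)|}{r}\,|\log r|\,\frac{dr}{r}<\infty,
\qquad
|\cN_r(\Sing(u)\cap K)|=o\Bigl(\frac{r}{|\log r|^2}\Bigr).
\]
Conversely, let $\omega>0$ be nondecreasing with $\int_0\omega(r)|\log r|\,dr/r<\infty$. Then some convex solution in $B_1$ satisfies $|\cN_r(\Sing(u)\cap\ol B_{3/4})|\ge c\,r\,\omega(r)$ for some $c>0$ and all small $r$.
\end{theorem}

\subsection{Main mechanism}

Sections and supporting planes are unavailable without convexity. We use the gap $v=w-u$ instead, where $w$ has the boundary values of $u$ on a ball and solves the equation with right-hand side $1/2$. The gap vanishes on the singular set. There are three steps.

\begin{enumerate}
\item The gap solves an equation in divergence form, which bounds the integrals of $1/v$ and $|D\log v|^2/\Delta u$. This already gives codimension $1+\alpha$.
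\item For $k\ge3$, the negative part of an admissible Hessian is bounded by $\sqrt{2\sigma_2}$. Hence the Laplacian obeys an approximate $(n-1)$-dimensional monotonicity formula. We apply it to a cutoff built from mollifications of $u$ and $w$, and find that the behavior of $u$ at one scale near a typical singular point persists along a much wider sheet. The energy of these sheets gives codimension $(1+5\alpha)/(1+3\alpha)$.
\item Near most singular points, $u+w$ is close to a convex function of one variable, with an error that gains a power of the radius. The slope increments of these profiles telescope over the scales, and this produces the square root in \eqref{eq:test}.
\end{enumerate}

The gap function and its divergence structure come from Li and Wu \cite{LW}; see also Qiu and Yan \cite{QY}. The test function in (i) is Moser's \cite{Mos}. Mixed Hessian masses of a solution and its mollifications were used by Lyu \cite{Lyu}. The formula in (ii) is modeled on the one for stationary varifolds \cite{All}, and other monotonicity formulas for Hessian equations are due to Urbas \cite{Urb01}. Our examples follow Mooney's scheme \cite{Moo15a,Moo15b}, in which a subsolution that is constant on a family of segments forces the solution to be singular there. The subsolutions themselves are different.

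\subsection{Organization}

Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:gap} proves the energy estimate. Theorem~\ref{thm:main}(i) is proved in Section~\ref{sec:strata}. The upper bounds in Theorems~\ref{thm:gauge} and~\ref{thm:tube} are proved in Section~\ref{sec:flat}. All the examples are in Section~\ref{sec:sharp}, and Section~\ref{sec:further} lists what remains open.

\section{Preliminaries and external estimates}\label{sec:prelim}

Throughout, $3\le k\le n$. A smooth function is \emph{admissible} if its Hessian lies in $\Gamma_k$.

\subsection{Algebraic facts}

Let $T_{l-1}(M)=D\sigma_l(M)$ be the Newton tensor. We use the following standard facts \cite{Gar,Wan}. The cone $\Gamma_k$ is convex, and $\sigma_k^{1/k}$ is concave on it and vanishes on its boundary. For $M\in\Gamma_k$ and $l\le k$, the matrix $T_{l-1}(M)$ is positive definite, has trace $(n-l+1)\sigma_{l-1}(M)$, and satisfies $T_{l-1}(M):M=l\sigma_l(M)$. For smooth $\phi$, the rows of $T_{l-1}(D^2\phi)$ are divergence free. The polarization of $\sigma_l$ is nonnegative on $\ol\Gamma_l$, so for $M,N\in\ol\Gamma_k$,
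\begin{equation}\label{eq:garding}
T_1(M):N\ge0,\qquad \sigma_2(M+N)\ge\sigma_2(M),\qquad T_{k-1}(M+N)\ge T_{k-1}(M).
\end{equation}

\begin{lemma}[Two matrix inequalities]\label{lem:alg}
If $M\in\Gamma_k$, then
\[
T_{k-1}(M)\ge\frac{\sigma_k(M)}{\tr M}\,I,\qquad M\ge-\sqrt{2\sigma_2(M)}\,I.
\]
\end{lemma}

\begin{proof}
The first inequality is well known; we recall the proof given in \cite[Section~2.1]{JLZ}. For a unit vector $\xi$, the ray $M-t\,\xi\otimes\xi$ meets $\partial\Gamma_k$ at some $0<t\le\tr M$. At that point $0=\sigma_k(M)-t\,T_{k-1}(M)\xi\cdot\xi$.

For the second, let $-\tau<0$ be an eigenvalue, and let $s_l$ be the elementary symmetric functions of the other eigenvalues. Since $\sigma_l(M)=s_l-\tau s_{l-1}>0$ for $l\le3$, we have $s_1>\tau$, $s_2>0$ and $s_3>\tau s_2$. Newton's inequality $s_1s_3\le\frac23s_2^2$ gives $s_2\ge\frac32\tau s_1$. Hence $\sigma_2(M)\ge\frac12\tau s_1\ge\frac12\tau^2$.
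\end{proof}

We also need the local mass bound of Trudinger and Wang \cite{TW}. If $\phi$ is admissible in $B_b$, $a<b$ and $l\le k$, then
\begin{equation}\label{eq:mass}
\int_{B_a}\sigma_l(D^2\phi)\le C(n,a,b)\|\phi\|_{L^\infty(B_b)}^l.
\end{equation}
It follows by induction from $l\int\chi\,\sigma_l(D^2\phi)=\int\phi\,T_{l-1}(D^2\phi):D^2\chi$, where $\chi$ is a cutoff.

\subsection{Solvability and interior estimates}

Viscosity solutions are defined with admissible test functions, as in \cite[Section~2]{Moo25} and \cite[Section~2]{Hu}. They obey the comparison principle and are stable under locally uniform limits.

\begin{theorem}[Classical estimates]\label{thm:classical}
Let $\lambda>0$ be a constant.
\begin{enumerate}
\item \textup{\cite{CNS}} For smooth boundary data, $\sigma_k(D^2\phi)=\lambda$ has a unique admissible solution $\phi\in C^\infty(\ol B_R)$.
\item \textup{\cite{Tru97}} A smooth admissible solution of this equation in $B_R$ satisfies $\|D\phi\|_{L^\infty(B_{R/2})}\le C(n,k)R^{-1}\|\phi\|_{L^\infty(B_R)}$.
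\item \textup{\cite[Theorem~4.1]{CW}} Let $O$ be bounded and open, and let $\phi,\tilde\phi\in C^\infty(O)\cap C(\ol O)$ be admissible. Suppose that $\sigma_k(D^2\phi)=1$ and $\tilde\phi>\phi$ in $O$, and that $\tilde\phi=\phi$ on $\partial O$. Then
\[
(\tilde\phi-\phi)^4|D^2\phi|\le C\bigl(n,k,\|D\phi\|_{L^\infty(O)},\|D\tilde\phi\|_{L^\infty(O)}\bigr).
\]
\end{enumerate}
\end{theorem}

For (iii) on arbitrary bounded open sets, see also \cite[Theorem~2.5]{Moo25} and \cite[Appendix~B]{Hu}. By (i) and comparison, the Dirichlet problem on a ball with continuous data has a unique viscosity solution, and this solution is a uniform limit of smooth ones.

\subsection{Mollification and measures}

Fix a smooth radial mollifier that is positive in $B_1$ and zero outside. We write $f_t$ for the mollification of $f$ at scale $t$. If $f$ is continuous and subharmonic, its mean over $\partial B_s(y)$ has derivative $c_ns^{1-n}\Delta f(B_s(y))$ in $s$. Integrating gives
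\begin{gather}
c\,t^{2-n}\Delta f(B_t(y))\le f_{2t}(y)-f_t(y)\le Ct^{2-n}\Delta f(B_{2t}(y)),\label{eq:moll}\\
0\le f_t(y)-f(y)\le C\int_0^ts^{1-n}\Delta f(B_s(y))\,ds.\label{eq:moll2}
\end{gather}

Frostman's lemma \cite[Chapter~II]{Car} says that a compact set $E$ has positive Hausdorff measure for a doubling gauge $g$ if and only if it carries a probability measure $\nu$ with $\nu(B_t(y))\le Cg(t)$ for all $y$ and all small $t$. For such a $\nu$ and any finite measure $\lambda$, Fubini's theorem gives
\begin{equation}\label{eq:fubini}
\int\lambda(B_t(x))\,d\nu(x)\le Cg(t)\,\lambda(\cN_t(E)).
\end{equation}

The examples use a special case of a theorem of Falconer \cite{Fal}, with the constant $1/2$ due to Solomyak \cite{Sol}.

\begin{theorem}[Dimension of generic self-affine sets]\label{thm:falconer}
Let $A$ be a diagonal $d\times d$ matrix with entries $0<a_1\le\dots\le a_d<1/2$, where $d\ge2$. Let $1<\theta<2$, and suppose that $N\,a_2^{2-\theta}a_3\cdots a_d\ge1$. Then, for almost every $(y_1,\dots,y_N)\in\R^{dN}$, the attractor of the maps $y\mapsto y_i+Ay$ has Hausdorff dimension at least $d-\theta$.
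\end{theorem}

\section{The gap function and its logarithmic energy}\label{sec:gap}

All the upper bounds are local. After a translation and a rescaling $u\mapsto R^{-2}u(R\,\cdot)$, we may assume that $\ol B_8\subset\Omega$ and consider only $\Sing(u)\cap\ol B_1$. Constants $c,C>0$ may depend on $n$, $k$ and $u$, but not on points, scales or approximation indices.

Let $w$ solve $\sigma_k(D^2w)=1/2$ in $B_8$ with $w=u$ on $\partial B_8$. Set
\[
v:=w-u,\qquad U:=u+w,\qquad Z:=\{x\in\ol B_1:v(x)=0\}.
\]
Choose smooth functions converging uniformly to $u$ on $\partial B_8$. Let $u^j,w^j$ be the smooth solutions with these boundary values and with right-hand sides $1$ and $1/2$. They converge uniformly to $u,w$, and they are uniformly Lipschitz in $B_7$. Put $v^j=w^j-u^j$ and $U^j=u^j+w^j$. Then
\begin{equation}\label{eq:gap}
-\dv(A^jDv^j)=\frac12,\qquad A^j:=\int_0^1T_{k-1}\bigl((1-t)D^2u^j+tD^2w^j\bigr)\,dt.
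\end{equation}
In particular $v^j>0$ in $B_8$, and $v\ge0$. By concavity of $\sigma_k^{1/k}$, the mollifications of $u$, $w$ and $U$ are admissible. The measures $\Delta u$ and $\Delta w$ are at least $c\,dx$, by Maclaurin's inequality.

\begin{lemma}[The gap vanishes at singular points]\label{lem:Z}
$\Sing(u)\cap\ol B_1\subset Z$.
\end{lemma}

\begin{proof}
Suppose $v(x)=3\tau>0$. For large $j$, the sets $\{v^j>\tau\}$ lie in a fixed compact subset of $B_8$, where $Du^j$ and $Dw^j$ are uniformly bounded. Theorem~\ref{thm:classical}(iii), applied to $u^j$ and $w^j-\tau$, bounds $D^2u^j$ on a fixed neighborhood of $x$. The equation is then concave and uniformly elliptic there. The Evans--Krylov and Schauder estimates \cite{CC} show that $u$ is smooth near $x$.
\end{proof}

\begin{proposition}[The energy measure]\label{prop:energy}
There is a finite Borel measure $\mu$ on $B_4$, with $\mu(\{v=0\})=0$, such that for every open $O\subset B_4$,
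\begin{gather}
\int_O\frac{dx}{v}+\int_O|\log v|^2\,d\Delta u\le\mu(O),\label{eq:E1}\\
\Bigl(\int_O\frac{|Dv|}{v}\,dx\Bigr)^2\le\mu(O)\,\Delta u(O).\label{eq:E2}
\end{gather}
\end{proposition}

\begin{proof}
Write $\Lambda=\log v^j$ and $A=A^j$. Let $\chi\in C_c^\infty(B_6)$ equal $1$ on $B_5$. Testing \eqref{eq:gap} with $\chi^2/v^j$ gives
\[
\frac12\int\frac{\chi^2}{v^j}
=2\int\chi\,AD\Lambda\cdot D\chi-\int\chi^2AD\Lambda\cdot D\Lambda
\le2\int AD\chi\cdot D\chi-\frac12\int\chi^2AD\Lambda\cdot D\Lambda.
\]
By \eqref{eq:mass}, $\int_{B_6}\tr A\le C$. By \eqref{eq:garding} and Lemma~\ref{lem:alg}, $A\ge\frac1kT_{k-1}(D^2u^j)\ge(k\Delta u^j)^{-1}I$. Therefore
\begin{equation}\label{eq:energy}
\int_{B_5}\Bigl(\frac1{v^j}+\frac{|D\Lambda|^2}{\Delta u^j}\Bigr)\le C.
\end{equation}

Now take $\chi\in C_c^\infty(B_5)$ equal to $1$ on $B_4$, and let $I=\int\chi^2\Lambda^2\Delta u^j$. Integrate by parts, and use $|Du^j|\le C$, $\Lambda^2\le C/v^j$, the Cauchy--Schwarz inequality and \eqref{eq:energy}. This gives
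\[
I\le C\int\chi^2|\Lambda||D\Lambda|+C\int_{B_5}\Lambda^2\le CI^{1/2}+C,
\]
so $I\le C$. For each $N$, the functions $\min\{N,|\log v^j|^2\}$ converge uniformly, while $\Delta u^j\rightharpoonup\Delta u$. Letting $j\to\infty$ and then $N\to\infty$ gives $\int_{B_4}|\log v|^2\,d\Delta u\le C$. Fatou's lemma gives $\int_{B_4}1/v\le C$. In particular, $\{v=0\}\cap B_4$ is null for both $dx$ and $\Delta u$.

Along a subsequence, the measures $|D\log v^j|^2(\Delta u^j)^{-1}dx$ converge weakly in $B_5$ to a finite measure $\mu_0$. On $B_4$, define
\[
\mu:=\mathbf 1_{\{v>0\}}\mu_0+v^{-1}dx+|\log v|^2\Delta u.
\]
Then \eqref{eq:E1} holds. If $\phi\in C_c(O\cap\{v>0\})$ and $0\le\phi\le1$, lower semicontinuity and the Cauchy--Schwarz inequality give
\[
\Bigl(\int\phi|D\log v|\Bigr)^2\le\liminf_j\Bigl(\int\phi|D\log v^j|\Bigr)^2\le\int\phi\,d\mu_0\int\phi\,d\Delta u.
\]
Taking the supremum over $\phi$ proves \eqref{eq:E2}.
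\end{proof}

\section{Monotonicity and the bound for the H\"older strata}\label{sec:strata}

Fix $\alpha\in[0,1]$. By \eqref{eq:moll} and Lemma~\ref{lem:Z}, the set $\Sing_\alpha(u)\cap\ol B_1$ is covered by the compact sets
\[
K_M:=\{x\in Z:\ \Delta u(B_t(x))\le Mt^{n-1+\alpha}\text{ for }0<t\le1\},\qquad M\in\mathbb N.
\]
It suffices to show that each $K_M$ is null for $\cH^{n-\kappa(\alpha)}$. The energy alone does this when $\alpha=0$ or $\alpha\ge1/3$.

\begin{lemma}[Codimension $1+\alpha$]\label{lem:easy}
$\cH^{n-1-\alpha}(K_M)=0$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:energy}, together with approximation by $\log(v+\eps)$, shows that $\log v\in W^{1,1}(B_4)$. Let $x\in K_M$ and $t_i=2^{-i}$. Since $v$ is Lipschitz and $v(x)=0$, the mean of $\log v$ over $B_{t_i}(x)$ is at most $C-i\log2$. By the Poincar\'e inequality, consecutive means differ by at most $Ct_i^{1-n}\int_{B_{t_i}(x)}|D\log v|$. This last quantity therefore does not tend to zero. By \eqref{eq:E2},
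\[
\limsup_{t\to0}t^{-(n-1-\alpha)}\mu(B_t(x))>0.
\]
Since $\mu(K_M)=0$, the density comparison theorem \cite[Theorem~6.9]{Mat} gives the conclusion.
\end{proof}

For the remaining range we need a monotonicity formula. Given an admissible $W$, write
\[
L_W\phi:=T_1(D^2W):D^2\phi=\dv\bigl(T_1(D^2W)D\phi\bigr).
\]

\begin{lemma}[Weighted monotonicity of the Laplacian]\label{lem:mono}
Let $W$ be admissible and $\varphi\ge0$ be smooth in $B_r(x)$, with bounded derivatives up to order two. For $0<\rho\le r$, with all balls centered at $x$,
\begin{align*}
\rho^{1-n}\int_{B_\rho}\varphi\,\Delta W\le{}& r^{1-n}\int_{B_r}\varphi\,\Delta W
+\int_\rho^rt^{2-n}\int_{B_t}|L_W\varphi|\,dy\,dt\\
&+\int_{B_r\setminus B_\rho}\frac{\varphi\sqrt{2\sigma_2(D^2W)}}{|y-x|^{n-1}}\,dy.
\end{align*}
\end{lemma}

\begin{proof}
Take $x=0$, and put $T=T_1(D^2W)=\Delta W\,I-D^2W$ and $J(t)=\int_{B_t}\varphi\Delta W$. Since $T$ is divergence free,
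\[
\int_{B_t}\frac{t^2-|y|^2}{2}L_W\varphi=\int_{B_t}TD\varphi\cdot y
=\frac1t\int_{\partial B_t}\varphi\,Ty\cdot y-(n-1)J(t).
\]
Lemma~\ref{lem:alg} gives $T\le(\Delta W+\sqrt{2\sigma_2(D^2W)})I$. Hence
\[
(t^{1-n}J)'\ge-t^{2-n}\int_{B_t}|L_W\varphi|-t^{1-n}\int_{\partial B_t}\varphi\sqrt{2\sigma_2(D^2W)}.
\]
Integrate from $\rho$ to $r$.
\end{proof}

For the rest of this section, let $0<\alpha<1/3$, so that $\kappa:=\kappa(\alpha)\in(1,4/3)$. Suppose, for a contradiction, that $\cH^{n-\kappa}(K_M)>0$. Then $K_M$ carries a probability measure $\nu$ with
\begin{equation}\label{eq:frostman}
\nu(B_t(y))\le Ct^{n-\kappa}\qquad(y\in\R^n,\ t>0).
\end{equation}
Constants may now depend on $\alpha$, $M$ and $\nu$ as well.

\begin{lemma}[Choice of a common scale]\label{lem:scale}
There are arbitrarily small $\rho$ for which one can find a Borel set $G\subset K_M$ with $\nu(G)\ge1/2$ and
\begin{equation}\label{eq:doubling}
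\rho^{2-n}\Delta U(B_{64\rho}(x))+v_{32\rho}(x)\le C\rho^{2-n}\Delta U(B_\rho(x))\qquad(x\in G).
\end{equation}
\end{lemma}

\begin{proof}
We have $ct^n\le\Delta U(B_t(x))\le C$ for $x\in Z$ and $t\le1$. So the nonnegative numbers
\[
\log\frac{\Delta U(B_{64\rho}(x))}{\Delta U(B_\rho(x))},\qquad \rho=64^{-i},\quad i_0\le i<2i_0,
\]
have sum at most $Ci_0$. For one of these radii $\rho$, their $\nu$-integral is at most $C$. Chebyshev's inequality then bounds the first term of \eqref{eq:doubling} outside a set of measure $1/4$.

Put $t=32\rho$. Since $v(x)=0$, we have $v_t(x)\le U_t(x)-U(x)$. Apply Lemma~\ref{lem:mono} to $U^j$ with $\varphi=1$, let $j\to\infty$, and insert the result in \eqref{eq:moll2}. This gives
\begin{equation}\label{eq:vt}
v_t(x)\le Ct^{2-n}\Delta U(\ol B_t(x))+e(x),\qquad
e(x):=Ct\liminf_j\int_{B_t(x)}\frac{\sqrt{\sigma_2(D^2U^j)}}{|y-x|^{n-1}}\,dy.
\end{equation}
The Cauchy--Schwarz inequality, \eqref{eq:fubini} and \eqref{eq:mass} give
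\[
\int\!\!\int_{B_s(x)}\sqrt{\sigma_2(D^2U^j)}\,dy\,d\nu(x)\le Cs^{n-\kappa/2}\qquad(s\le t).
\]
Sum over $s=2^{-i}t$ and use Fatou's lemma. Since $\kappa\le4/3$, we obtain $\int e\,d\nu\le Ct^{2-\kappa/2}\le Ct^\kappa$.

On the other hand, Jensen's inequality and \eqref{eq:E1} give $1/v_t(x)\le Ct^{-n}\mu(B_t(x))$. Hence
\[
\int\frac{d\nu}{v_t}\le Ct^{-\kappa}\mu(\{v\le Ct\})=o(t^{-\kappa}).
\]
For small $\rho$, it follows that $e\le v_t/2$ outside a set of measure $1/4$. Outside that set, $e$ can be absorbed into the left side of \eqref{eq:vt}.
\end{proof}

Fix such $\rho$ and $G$. For $H\in2^{\mathbb Z}$, let
\[
G_H:=\{x\in G:H\le\rho^{2-n}\Delta U(B_\rho(x))<2H\},\qquad h:=\min\{H,\rho^{1+\alpha}\},\qquad W:=U_{4\rho}.
\]
Since $U$ is Lipschitz, $G_H$ is empty unless $H\le C\rho$. The next lemma isolates the region where, at scale $\rho$, the pair $(u,w)$ looks as it does near $G_H$.

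\begin{lemma}[A cutoff with small support]\label{lem:cutoff}
If $G_H\ne\varnothing$, there is a smooth $\varphi:\ol B_2\to[0,1]$ such that:
\begin{enumerate}
\item $\varphi=1$ and $\Delta W\ge cH\rho^{-2}$ on $B_\rho(x)$, for every $x\in G_H$;
\item $\Delta W\le CH\rho^{-2}$ on $\{\varphi>0\}$;
\item $|\{\varphi>0\}|\le C\eps h$, where $\eps=\eps(\rho)>0$ is independent of $H$ and tends to $0$ with $\rho$;
\item $\int_{B_2}|L_W\varphi|\le C/h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the nonnegative smooth functions
\[
f_1=v_{16\rho}+(U_{32\rho}-U_{16\rho}),\qquad f_2=u_{32\rho}-u_{16\rho},\qquad f_3=U_{4\rho}-U_{2\rho}.
\]
Let $x\in G_H$ and $y\in B_\rho(x)$. Then $B_\rho(x)\subset B_{2\rho}(y)$, $B_{32\rho}(y)\subset B_{64\rho}(x)$, and $v_{16\rho}(y)\le Cv_{32\rho}(x)$. By \eqref{eq:moll}, \eqref{eq:doubling} and the definition of $K_M$, there is a constant $C_1$ such that
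\[
f_1(y)\le C_1H,\qquad f_2(y)\le C_1h,\qquad f_3(y)\ge H/C_1.
\]
Also $\Delta W(y)\ge c\rho^{-n}\Delta U(B_{2\rho}(y))\ge cH\rho^{-2}$. Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
g_1=\frac{f_1}{C_1H},\qquad g_2=\frac{f_2}{C_1h},\qquad g_3=3-\frac{2C_1f_3}{H},\qquad \varphi=\zeta(g_1)\zeta(g_2)\zeta(g_3).
\]
Then (i) holds. So does (ii), because $\Delta W\le C\rho^{-2}f_1$ by \eqref{eq:moll}.

For (iii), we claim that
\begin{equation}\label{eq:local}
\mu(B_{8\rho}(y))\ge c\rho^n/h\qquad\text{whenever }\varphi(y)>0.
\end{equation}
At such a point, $f_1\le2C_1H$, $f_2\le2C_1h$ and $f_3\ge H/(2C_1)$. Since $|\Delta v|\le\Delta U$, the function $\tilde v(\xi)=v(y+\rho\xi)/H$ satisfies
\begin{equation}\label{eq:compact}
\tilde v\ge0,\qquad\int_{B_8}\tilde v+|\Delta\tilde v|(B_8)\le C.
\end{equation}
Jensen's inequality and \eqref{eq:E1} give $\mu(B_{8\rho}(y))\ge c\rho^n/H$. This proves \eqref{eq:local} if $h\ge H/(16C_1^2)$. Otherwise, since $v=U-2u$,
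\begin{equation}\label{eq:nonconstant}
\tilde v_4(0)-\tilde v_2(0)=\frac{f_3(y)-2f_2(y)}{H}\ge\frac1{4C_1}.
\end{equation}
The functions satisfying \eqref{eq:compact} are bounded in $W^{1,1}(B_4)$, hence precompact in $L^1(B_4)$. Condition \eqref{eq:nonconstant} passes to $L^1(B_4)$ limits and excludes constants. By lower semicontinuity of the total variation, $\int_{B_4}|D\log(1+\tilde v)|\ge c$. Thus $\int_{B_{4\rho}(y)}|Dv|/v\ge c\rho^{n-1}$. Moreover $\Delta u(B_{4\rho}(y))\le C\rho^{n-2}f_2(y)\le C\rho^{n-2}h$. Now \eqref{eq:E2} gives \eqref{eq:local}.

On each ball in \eqref{eq:local} we have $v\le C_2\rho$, because $v$ is Lipschitz and has mean at most $CH\le C\rho$ there. Integrating \eqref{eq:local} in $y$ proves (iii), with $\eps=\rho+\mu(\{v\le C_2\rho\})$.

For (iv), write $T=T_1(D^2W)$, so that $\int_{B_4}\tr T\le C$. If $\phi$ is one of the mollifications of $u$ or $w$ used above, then $L_W\phi\ge0$ by \eqref{eq:garding}. Two integrations by parts against a cutoff give $\int_{B_3}L_W\phi\le C$. Consequently
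\[
\|g_i\|_{L^\infty(B_3)}+\|L_Wg_i\|_{L^1(B_3)}\le C/h\qquad(i=1,2,3).
\]
Next,
\[
L_W\sqrt{1+g_i^2}\ge-|L_Wg_i|+(1+g_i^2)^{-3/2}\,TDg_i\cdot Dg_i.
\]
Integrate this against a cutoff supported in $B_3$, and move $L_W$ onto the cutoff on the left side. The result is $\int_{B_2\cap\{|g_i|\le2\}}TDg_i\cdot Dg_i\le C/h$. Finally, since $T>0$, the chain rule gives
\[
|L_W\varphi|\le C\sum_i\bigl(|L_Wg_i|+\mathbf 1_{\{1\le g_i\le2\}}TDg_i\cdot Dg_i\bigr).
\]
This proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(i)}]
By Lemma~\ref{lem:easy}, it remains to contradict \eqref{eq:frostman}. Let $\rho\le r\le1$. Apply Lemma~\ref{lem:mono} at each $x\in G_H$ with the cutoff just constructed. The left side is at least $cH/\rho$. Integrate over $G_H$ with respect to $\nu$. For the first two terms on the right, use \eqref{eq:fubini} and Lemma~\ref{lem:cutoff}. For the third, use
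\[
\int_{|x-y|\ge\rho}\frac{d\nu(x)}{|x-y|^{n-1}}\le C\rho^{1-\kappa},\qquad
\int_{B_2}\varphi\sqrt{\sigma_2(D^2W)}\le C(\eps h)^{1/2}.
\]
The first of these holds because $\kappa>1$, and the second follows from \eqref{eq:mass} and Lemma~\ref{lem:cutoff}(iii). We obtain
\begin{equation}\label{eq:three}
\nu(G_H)\le C\Bigl(\frac{\eps h}{\rho}\,r^{1-\kappa}+\frac{\rho}{hH}\,r^{3-\kappa}+\frac{(\eps h)^{1/2}}{H}\,\rho^{2-\kappa}\Bigr).
\end{equation}
When $r=\rho$, the last two terms can be omitted.

Set $r_*=(\eps H)^{1/2}h/\rho$, which is less than $1$ for small $\rho$. At $r=r_*$, each of the first two terms equals $(\eps/H)^{1/2}r_*^{2-\kappa}$. If $r_*\ge\rho$, take $r=r_*$; the third term is no larger than the first two, since $h\le H$. If $r_*<\rho$, take $r=\rho$ and use $\rho^{1-\kappa}\le r_*^{1-\kappa}$. In either case,
\[
\nu(G_H)\le C(\eps/H)^{1/2}r_*^{2-\kappa}=C\eps^{(3-\kappa)/2}(h/\rho)^{2-\kappa}H^{(1-\kappa)/2}.
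\]
Write $H=\theta\rho^{1+\alpha}$. The definition of $\kappa$ says exactly that $\alpha(2-\kappa)=(1+\alpha)(\kappa-1)/2$, so the powers of $\rho$ cancel:
\[
\nu(G_H)\le C\eps^{(3-\kappa)/2}\min\bigl\{\theta^{(5-3\kappa)/2},\ \theta^{-(\kappa-1)/2}\bigr\}.
\]
Since $1<\kappa<4/3$, summing over $H\in2^{\mathbb Z}$ gives $1/2\le\nu(G)\le C\eps(\rho)^{(3-\kappa)/2}$. This is false for small $\rho$.
\end{proof}

\section{One-dimensional profiles and the integral tests}\label{sec:flat}

\begin{lemma}[Small $\sigma_2$ mass forces flatness]\label{lem:flat}
Let $N=n(n+2)$ and $0<\eta\le1/8$. Let $\phi^1,\phi^2$ be admissible and $L$-Lipschitz in $B_1$. Put $\phi=\phi^1+\phi^2$ and $f=\phi^2-\phi^1$, and assume that $\int_{B_1}\sigma_2(D^2\phi)\le\eta^N$. Then there are a unit vector $e$, a vector $p$, and a convex function $g$ of one variable such that
\begin{align*}
|\phi(y)-p\cdot y-g(e\cdot y)|&\le C\eta^2&&(y\in B_\eta),\\
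f(y)+f(-y)-2f(0)&\le C\eta^2&&(y\in B_\eta\cap e^\perp),
\end{align*}
where $C=C(n,L)$.
\end{lemma}

\begin{proof}
Let $s=\eta^n$, so that $\eta^N=s^{n+2}$. By \eqref{eq:garding}, Lemma~\ref{lem:alg} and the Cauchy--Schwarz inequality, $D^2\phi^i_s\ge-CsI$ in $B_{3/4}$. So the functions $\tilde\phi^i=\phi^i_s+Cs|y|^2$ are convex there, and they lie within $Cs$ of $\phi^i$. Put $W=\tilde\phi^1+\tilde\phi^2$. For a cutoff $\chi$ supported in $B_{3/4}$,
\[
\int\chi\bigl(\sigma_2(D^2W)-\sigma_2(D^2\phi)\bigr)=\frac12\int(W-\phi)\,T_1(D^2W+D^2\phi):D^2\chi\le Cs.
\]
Hence $\int_{B_{1/2}}\sigma_2(D^2W)\le C\eta^n$.

We claim that every triangle with vertices in $DW(\ol B_\eta)$ has inradius $\tau\le C\eta$. Let $\bar p$ be its incenter, and let $V$ be the two-dimensional subspace parallel to it. The tangent planes of $W$ corresponding to the three vertices give
\[
W(y'+y'')-W(0)\ge\bar p\cdot y'+\tau|y'|-C\eta
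\]
for $y'\in V$ with $|y'|\le1/4$ and $y''\in V^\perp$ with $|y''|<\eta$. At $y'=0$ the left side is at most $C\eta$. Suppose that $\tau$ exceeds a large multiple of $\eta$. Then, for every $q\in V$ with $|q|<\tau/2$, the function $y'\mapsto W(y'+y'')-(\bar p+q)\cdot y'$ has an interior minimum in the disk $|y'|\le1/4$. Thus, on each slice, the gradient of the restriction of $W$ covers a disk of radius $\tau/2$. By convexity, $\det(D^2W|_V)\le\sigma_2(D^2W)$. Integrating over $y''$ gives $\tau^2\eta^{n-2}\le C\eta^n$, which proves the claim.

The height of a triangle over its longest side is at most three times its inradius. Therefore $DW(\ol B_\eta)$ lies within $C\eta$ of a line through two of its points at maximal distance. Let $e$ be the direction of this line, let $p$ be the projection of $DW(0)$ to $e^\perp$, and put $g(t)=W(te)$. Then $|W(y)-p\cdot y-g(e\cdot y)|\le C\eta^2$ in $B_\eta$. Since $s\le\eta^2$, the first assertion follows. For the second, note that the second difference of $\tilde\phi^2-\tilde\phi^1$ is at most that of $W$, because $\tilde\phi^1$ is convex.
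\end{proof}

We return to the setting of Section~\ref{sec:gap}. By \eqref{eq:mass}, we may assume that the measures $\sigma_2(D^2U^j)\,dx$ converge weakly in $B_5$ to a finite measure $\lambda$. Fix $\delta=1/(8(N+2))$. For small $r$, put
\[
\eta=r^{4\delta},\qquad R=r/\eta,\qquad O_r=\{y\in B_4:r^{1+2\delta}<v(y)<r^{1+\delta}\}.
\]
Call a point $x\in Z$ \emph{flat at scale $r$} if
\[
\lambda(\ol B_R(x))<\eta^NR^{n-2}\qquad\text{and}\qquad|\{v\le r^{1+\delta}\}\cap B_r(x)|<r^{n+\delta/2}.
\]

\begin{lemma}[Most points are flat]\label{lem:count}
An $r$-separated subset of $Z$ contains at most $Cr^{1-n+\delta/2}$ points that are not flat at scale $r$.
\end{lemma}

\begin{proof}
The balls $\ol B_R(x)$ centered at these points overlap at most $C\eta^{-n}$ times. So the first condition fails at no more than $C\eta^{-n-N}R^{2-n}=Cr^{3/2-n}$ points. By \eqref{eq:E1}, $|\{v\le r^{1+\delta}\}\cap B_4|\le Cr^{1+\delta}$. So the second condition fails at no more than $Cr^{1-n+\delta/2}$ points.
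\end{proof}

For $x\in Z$ and $t\le1$, define the mean slope
\[
m(x,t):=\frac1{t\,|\partial B_t|}\int_{\partial B_t(x)}\bigl(U-U(x)\bigr).
\]
Since $U$ is subharmonic and Lipschitz, $0\le m\le C$.

\begin{proposition}[Crossing a layer at a flat point]\label{prop:cross}
Let $r$ be small, let $x$ be flat at scale $r$, and put $O=O_r\cap B_{r/8}(x)$. Then
\begin{gather}
\int_O\frac{|Dv|}{v}\ge c\,r^{n-1}|\log r|,\label{eq:cross}\\
\Delta U(O)\le Cr^{n-1}\gamma(x,r),\qquad\gamma(x,r):=m(x,r)-m(x,r^{1+3\delta})+C_3r^\delta,\label{eq:gamma}
\end{gather}
for a suitable constant $C_3$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:flat} to $R^{-1}u^j(x+R\,\cdot)$ and $R^{-1}w^j(x+R\,\cdot)$. Here $j$ is so large that the mass hypothesis holds and $|u^j-u|+|w^j-w|\le r^2$. Recall that $v$ is nonnegative and Lipschitz, with $v(x)=0$. After scaling back, we find $e$, $p$ and a convex $g$ such that, for $|y|\le r$,
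\begin{equation}\label{eq:profile}
|U(x+y)-p\cdot y-g(e\cdot y)|\le Cr^{1+4\delta},\qquad v(x+y)\le Cr^{1+4\delta}+C|e\cdot y|.
\end{equation}

Consider the segments $\{x+y'+te:0\le t\le r/16\}$ with $y'\perp e$ and $|y'|<r/16$. They lie in $B_{r/8}(x)$, and each starts at a point where $v<r^{1+2\delta}$. By the second flatness condition, at least half of them, measured in $y'$, contain a point where $v>r^{1+\delta}$. On each such segment, the variation of $\log v$ inside $O_r$ is at least $\delta|\log r|$. This proves \eqref{eq:cross}.

Put $a=r^{1+3\delta}$. By \eqref{eq:profile}, every point $x+y\in O$ has $|e\cdot y|\ge2a$. Write $y=y'+te$ with $y'\perp e$, and choose a nonnegative cutoff $\chi(y')\zeta(t)$ that equals $1$ on $\{|y'|\le r/8,\ 2a\le|t|\le r/8\}$ and is supported in $\{|y'|\le r/4,\ a\le|t|\le r/4\}$. We may take $\chi,\zeta\le1$ and $\int|\Delta(\chi\zeta)|\le Cr^{n-1}/a$. Testing $\Delta U$ with this cutoff and using \eqref{eq:profile} gives
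\begin{equation}\label{eq:g2}
\Delta U(O)\le Cr^{n-1}\bigl(g''(\{a\le|t|\le r/4\})+r^\delta\bigr).
\end{equation}

The identity $g(b)+g(-b)-2g(0)=\int(|b|-|t|)_+\,g''(dt)$ shows that the mean slope of $p\cdot y+g(e\cdot y)$ at the origin, at radius $s$, is
\[
\int K(|t|/s)\,g''(dt),\qquad K(\tau):=\frac1{2|\partial B_1|}\int_{\partial B_1}(|\xi_n|-\tau)_+\,d\xi.
\]
The function $K$ is nonincreasing, vanishes on $[1,\infty)$, and has $K(1/4)>0$. Subtract the mean slopes at $s=r$ and $s=a$, and use \eqref{eq:profile} again. This gives
\[
K(1/4)\,g''(\{a\le|t|\le r/4\})\le m(x,r)-m(x,a)+Cr^\delta.
\]
Together with \eqref{eq:g2}, this proves \eqref{eq:gamma}.
\end{proof}

We sum over scales with the measure $d\varsigma=dr/(r|\log r|)$, which is invariant under the maps $r\mapsto r^b$, $b>0$. A given point belongs to $O_r$ only for $r$ in a set of $\varsigma$-measure at most $\log\frac{1+2\delta}{1+\delta}$. Therefore
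\begin{equation}\label{eq:layers}
\int_0\mu(O_r)\,d\varsigma(r)<\infty.
\end{equation}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:gauge}]
Suppose that $\cH^{n-1,\psi}(Z)>0$. Take a probability measure $\nu$ on $Z$ with $\nu(B_r(y))\le Cr^{n-1}\psi(r)$. By Lemma~\ref{lem:count}, for small $r$ the points that are not flat at scale $r$ have measure at most $Cr^{\delta/2}\psi(r)\le r^{\delta/4}$.

At a flat point, \eqref{eq:E2} and Proposition~\ref{prop:cross} give $\gamma(x,r)\ge0$ and
\[
r^{n-1}|\log r|^2\le C\gamma(x,r)\,\mu(O_r\cap B_r(x)).
\]
Divide by $r^{n-1}\psi(r)$, take square roots, and use the arithmetic--geometric mean inequality:
\[
\frac{c\,|\log r|}{\sqrt{\psi(r)}}\le\gamma(x,r)+\frac{\mu(O_r\cap B_r(x))}{r^{n-1}\psi(r)}.
\]
Integrate over the flat points, using \eqref{eq:fubini} and the bound $|\gamma|\le C$ on all of $Z$. With $\bar m(t)=\int m(x,t)\,d\nu(x)$, we get
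\[
\frac{c\,|\log r|}{\sqrt{\psi(r)}}\le\bar m(r)-\bar m(r^{1+3\delta})+Cr^{\delta/4}+C\mu(O_r).
\]
Now integrate with respect to $\varsigma$ over $(r_1,r_0)$, with $r_0$ small and fixed. By the invariance of $\varsigma$, the first two terms together contribute at most $\log(1+3\delta)\sup\bar m$. The other terms have bounded integrals, by \eqref{eq:layers}. Letting $r_1\to0$ shows that the integral in \eqref{eq:test} converges. In view of Lemma~\ref{lem:Z}, this proves the assertion.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:tube}]
Let $x$ and $O$ be as in Proposition~\ref{prop:cross}. Since $|\log v|\ge|\log r|$ on $O$, \eqref{eq:E1} gives $\Delta u(O)\le\mu(O)|\log r|^{-2}$. By \eqref{eq:E2} and \eqref{eq:cross}, it follows that $\mu(O)\ge cr^{n-1}|\log r|^2$.

Take a maximal $r$-separated subset of $Z$. The balls $B_{r/8}(x)$ centered at its points are disjoint, and the balls $B_{2r}(x)$ cover $\cN_r(Z)$. With Lemma~\ref{lem:count}, we obtain
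\[
|\cN_r(Z)|\le Cr^{1+\delta/2}+\frac{Cr\,\mu(O_r)}{|\log r|^2}.
\]
The integral bound follows from \eqref{eq:layers}. The other bound follows from $\mu(O_r)\le\mu(\{v<r\})\to0$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

The following lemma combines the comparison argument of \cite{Moo15a} with the cylindrical extension used in \cite{Hu,Lyu}.

\begin{lemma}[From subsolutions to singular solutions]\label{lem:transfer}
Let $3\le l\le k$. Let $\underline u$ be continuous and convex on the closed unit ball of $\R^l$, with Monge--Amp\`ere measure at least $dx$. Suppose that $\underline u$ is constant on the chord in $\{y\}\times\R$, for each $y$ in a set $E\subset\R^{l-1}$. Let $u$ solve $\det D^2u=1$ in that ball, with the boundary values of $\underline u$. Then
\[
u(x_1,\dots,x_l)+\tfrac12(x_{l+1}^2+\dots+x_k^2)
\]
is a convex solution of \eqref{eq:main} in $B_1\subset\R^n$, and its singular set contains $(E\times\R^{n-l+1})\cap B_1$.
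\end{lemma}

\begin{proof}
The function $u$ is a uniform limit of smooth convex solutions. Their extensions solve \eqref{eq:main}, so the extension of $u$ does too. The comparison principle for Monge--Amp\`ere measures \cite[Chapter~1]{Gut} gives $u\ge\underline u$. On the given chords, convexity gives $u\le\underline u$. So $u$ is constant on each of them. A convex $C^2$ solution of $\det D^2u=1$ cannot be constant on a segment.
\end{proof}

\subsection{Self-affine singular sets}

To control the regularity of the examples we use an estimate of Trudinger for balls \cite{Tru87}; see also \cite[Lemma~2.3]{JLZ}. We include the short proof in the case that we need.

\begin{lemma}[A Hessian bound linear in the data]\label{lem:ball}
Let $u,\phi$ be smooth and convex on $\ol B_1\subset\R^k$, with $\det D^2u=1\le\det D^2\phi$ and $u=\phi$ on $\partial B_1$. Then
\[
(1-|x|^2)\Delta u\le\sup\Delta\phi+4\sup|\phi|.
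\]
\end{lemma}

\begin{proof}
Let $L=u^{ab}\partial_{ab}$ and $Q=(\delta_{ij}-x_ix_j)u_{ij}$, so that $Q\ge(1-|x|^2)\Delta u$. Differentiating the equation gives $Lu_i=0$ and $Lu_{\xi\xi}\ge0$ for every $\xi$. Hence $LQ\ge-2k=-2Lu$, and $Q+2u$ attains its maximum on $\partial B_1$. There $Q$ is the tangential trace of $D^2u$. Since $u\ge\phi$, with equality on the sphere, this trace is at most the tangential trace of $D^2\phi$. Finally, $|u|\le\sup|\phi|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)}]
\emph{Step 1: exponents.} Let $d=k-1$. Choose $1>\beta_1\ge\dots\ge\beta_d\ge1/2$ with
\[
\beta_1=\frac1{1+\alpha},\qquad\beta_2=\min\Bigl\{\beta_1,\frac32-\beta_1\Bigr\},\qquad\sum_i\beta_i=\frac k2.
\]
To do so, distribute the total excess $\sum_i(\beta_i-\frac12)=\frac12$ greedily, in portions of size at most $\beta_1-\frac12$. There is enough room, because $d(\beta_1-\frac12)\ge\frac12$ is equivalent to $\alpha\le1-2/k$. In both ranges of \eqref{eq:kappa},
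\begin{equation}\label{eq:beta}
\kappa(\alpha)=1+\frac{1-\beta_1}{\beta_2}.
\end{equation}

For small $h>0$, let $A=\operatorname{diag}(h^{\beta_i})$ and $\delta_i=Kh^{1-\beta_i}$, where $K=20d$. Let $p_1,\dots,p_N$ be the points of the lattice $\prod_i\delta_i\mathbb Z$ in $B_{1/100}\subset\R^d$. Then $N\ge c(d)h^{1-k/2}$. Choose any points $y_a\in p_a+AB_1$, put $S_a(y)=y_a+Ay$, and let $E$ be the attractor of these maps. If $\kappa(\alpha)<\theta<2$, then \eqref{eq:beta} gives
\[
Nh^{(2-\theta)\beta_2+\beta_3+\dots+\beta_d}\ge c(d)\,h^{-(\theta-\kappa(\alpha))\beta_2}\longrightarrow\infty\qquad(h\to0).
\]
The permitted translations form an open set. By Theorem~\ref{thm:falconer}, we can fix a small $h$ and points $y_a$ for which $\dim_{\cH}E\ge d-\kappa(\alpha)-\eps$.

\smallskip
\emph{Step 2: a convex generator.} We construct a smooth function $P$ on $\R^d$ with $D^2P\ge\frac12I$, such that $P-\frac12|y|^2$ has compact support in $B_1$ and $D^2P=hA^{-2}$ on every $S_a(B_1)$.

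Let $\vartheta(t)=t^2/2$ for $|t|\le2$, and $\vartheta(t)=2|t|-2$ otherwise. Define convex functions
\[
P_a(y)=p_a\cdot y-\tfrac12|p_a|^2+\sum_i\bigl(h-\tfrac12h^{2\beta_i}\bigr)\,\vartheta\bigl(h^{-\beta_i}(y-y_a)_i\bigr).
\]
Let $y\in S_a(\ol B_2)$ and $b\ne a$, and write $p_b-p_a=(m_i\delta_i)_i$ with $m_i\in\mathbb Z$. Then
\[
|(y-p_a)_i|\le3h^{\beta_i}\le3\delta_i/K,\qquad|(y-y_b)_i|\le|m_i|\delta_i+4h^{\beta_i}.
\]
Since $0\le\vartheta(t)\le2|t|$ and $\delta_i^2\ge K^2h$,
\[
P_a(y)-P_b(y)\ge\Bigl(\frac12-\frac5K\Bigr)\sum_im_i^2\delta_i^2-8dh\ge\Bigl(\frac{K^2}4-8d\Bigr)h>0.
\]
In particular, the sets $S_a(\ol B_2)$ are disjoint. For small $h$ they lie in $B_{1/4}$, and $|P_a(y)|\le(1+|y|)/50$ everywhere. In the function
\[
\max\Bigl\{\max_aP_a(y)+\tfrac14|y|^2+\tfrac1{16},\ \tfrac12|y|^2\Bigr\},
\]
the first entry is therefore the larger on $B_{1/4}$, and the second is the larger outside $B_{3/4}$. Mollifying this function at a sufficiently small scale and subtracting a constant gives $P$.

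\smallskip
\emph{Step 3: iteration.} Let $V$ be smooth and positive, equal to $h$ on $B_{1/4}$ and to $1$ outside $B_{3/4}$. On $\R^d\times[-1,1]$, put
\[
q(y,z)=\tfrac12|y|^2+\tau z^2,\qquad\tilde q(y,z)=P(y)+\tau z^2V(y).
\]
The $yy$ block of $D^2\tilde q$ is at least $(\frac12-O(\tau))I$, the mixed entries are $O(\tau)$, and the $zz$ entry is $2\tau V$. So we can fix $\tau>0$ such that $D^2\tilde q$ is uniformly positive definite. For $y\in S_a(B_1)$, the function $\tilde q(y,z)-hq(S_a^{-1}y,z)$ is affine in $y$ and independent of $z$.

For a word $\mathbf a=(a_1,\dots,a_m)$, write $S_{\mathbf a}=S_{a_1}\circ\dots\circ S_{a_m}$. Define $\phi^0=q$ and
\[
\phi^{m+1}(y,z)=\phi^m(y,z)+h^m\sum_{|\mathbf a|=m}(\tilde q-q)(S_{\mathbf a}^{-1}y,z).
\]
By induction, over $S_{\mathbf a}(B_1)$ with $|\mathbf a|=m$, the functions $\phi^m$ and $\phi^{m+1}$ equal $h^mq(S_{\mathbf a}^{-1}y,z)$ and $h^m\tilde q(S_{\mathbf a}^{-1}y,z)$, up to an affine function of $y$. Elsewhere $\phi^{m+1}=\phi^m$. The rescaling preserves Hessian determinants, because $h^k(\det A)^{-2}=1$. So each $\phi^m$ is smooth and convex, and with $\rho_m=h^{m\beta_1}$,
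\[
\det D^2\phi^m\ge c,\qquad|\phi^{m+1}-\phi^m|\le C\rho_m^{1+\alpha},\qquad|D^2\phi^m|\le C\rho_m^{\alpha-1}.
\]
After multiplying all $\phi^m$ by one constant, we may take $c=1$. For $y\in E$ we have $|\partial_z\phi^m(y,z)|\le Ch^m$. Thus $\underline u=\lim\phi^m$ satisfies the hypotheses of Lemma~\ref{lem:transfer} with $l=k$. By the product inequality for Hausdorff dimension \cite[Chapter~8]{Mat}, the resulting singular set has dimension at least $n-\kappa(\alpha)-\eps$.

\smallskip
\emph{Step 4: regularity.} Let $u^m$ solve $\det D^2u^m=1$ in the unit ball of $\R^k$, with boundary values $\phi^m$. By comparison, $u^m\to u$ and $|u^{m+1}-u^m|\le C\rho_m^{1+\alpha}$. On any smaller ball, Lemma~\ref{lem:ball} gives $|D^2u^m|\le C\rho_m^{\alpha-1}$, and interpolation gives $|Du^{m+1}-Du^m|\le C\rho_m^\alpha$. Hence
\[
|Du(x)-Du(x')|\le C\rho_m^\alpha+C\rho_m^{\alpha-1}|x-x'|
\]
for every $m$. Choosing $\rho_m$ comparable to $|x-x'|$ shows that $u\in C^{1,\alpha}_{\rm loc}$.
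\end{proof}

\subsection{Examples for the integral tests}

We work in $\R^3$. Let $\cI$ be a family of disjoint open intervals that fill $(-1,1)$ up to a null set, and let $E=(-1,1)\setminus\bigcup\cI$. Define $\varrho(x)=(x-a)(a'-x)$ on each $(a,a')\in\cI$, and $\varrho=0$ elsewhere. The function $\varrho+x^2$ is convex, being the supremum of $x^2$ and a family of affine functions. Also,
\begin{equation}\label{eq:rho}
\int_I\varrho^{-\theta}\le C|I|^{1-2\theta}\qquad(I\in\cI,\ 0\le\theta\le1/2).
\end{equation}

\begin{lemma}[A criterion for singular cylinders]\label{lem:cyl}
Let $F(x,t,z)$ be convex and Lipschitz on $[-1,1]\times[0,2]\times[-1,1]$. Assume that $F$ is nondecreasing in $t$ and that $F(x,0,z)$ does not depend on $z$. Assume also that, for some nonnegative $b\in L^1(-1,1)$,
\begin{equation}\label{eq:crit}
\det\bigl(D^2F+b(x)\,e_1\otimes e_1\bigr)\ge c>0\qquad\text{almost everywhere on }\{t>\varrho(x)\}.
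\end{equation}
Then some convex solution of \eqref{eq:main} in $B_1$ is singular on $(E\times\{0\}\times\R^{n-2})\cap B_1$.
\end{lemma}

\begin{proof}
Let $L$ be the Lipschitz constant of $F$, let $B''=b$, and put
\[
\underline u(x,y,z)=B(x)+Lx^2+F(x,|y|+\varrho(x),z).
\]
The function $F$ is a supremum of affine functions with $t$-slope $\beta\in[0,L]$, and $Lx^2+\beta(|y|+\varrho(x))$ is convex for each such $\beta$. So $\underline u$ is convex.

Off a closed null set, the map $(x,y,z)\mapsto(x,|y|+\varrho(x),z)$ is a local diffeomorphism, whose differential $J$ has determinant $\pm1$. Since $\varrho''=-2$ there, almost everywhere
\[
D^2\underline u=J^T\bigl(D^2F+(b+2L-2F_t)\,e_1\otimes e_1\bigr)J.
\]
Hence the Monge--Amp\`ere measure of $\underline u$ is at least $c\,dx$. For $x\in E$, the value $\underline u(x,0,z)$ is independent of $z$. Apply Lemma~\ref{lem:transfer}, with $l=3$, to a multiple of $\underline u$.
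\end{proof}

The building blocks for $F$ are the functions
\[
\Phi_\beta(t,z)=t^{1+\beta}\Bigl(1+\frac{\beta z^2}8\Bigr),\qquad0<\beta\le1,\quad t\ge0,\quad|z|\le1.
\]
They are increasing in $t$. For $t\le2$ they are uniformly Lipschitz and at most $3t$. They are convex, since $\partial_z^2\Phi_\beta>0$ for $t>0$ and
\begin{equation}\label{eq:Phi}
\det D^2\Phi_\beta=\frac{\beta^2(1+\beta)}4\,t^{2\beta}\Bigl(1+\frac{\beta z^2}8-\frac{(1+\beta)z^2}4\Bigr)\ge\frac{\beta^2}8\,t^{2\beta}.
\end{equation}
We use the scales $r_m=2^{-2^m}$, for which $r_{m+1}=r_m^2$.

\begin{proof}[Proof of the second assertion of Theorem~\ref{thm:gauge}]
\emph{Step 1: the Cantor set.} The convergence of the integral and the monotonicity of $\psi$ give $\sum2^m\psi(r_m)^{-1/2}<\infty$. Let $\lambda_m$ be the least integer power of $2$ that is at least
\[
\sup_{i\ge m}2^{i-m}\bigl(\psi(r_i)^{-1}+8^{-i}\bigr).
\]
Then
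\begin{equation}\label{eq:lambda}
\lambda_m\ge\psi(r_m)^{-1}+8^{-m},\qquad\lambda_{m+1}\le\lambda_m/2,\qquad\sum2^m\lambda_m^{1/2}<\infty.
\end{equation}
The last property follows from $\sum_{m\le i}2^m2^{(i-m)/2}\le C2^i$.

Fix $m_0\ge5$ with $\lambda_{m_0}\le1/2$, and let $E_{m_0}=[0,\lambda_{m_0}]$. Given $E_{m-1}$, divide it into cells of length $r_m$. In each cell keep the concentric closed interval of length $r_m\lambda_m/\lambda_{m-1}$, and call the union of these intervals $E_m$. The retained length is a power of $2$ and is at least $r_{m+1}$, so the process can continue. We have $|E_m|=\lambda_m$. The two open end intervals of each cell are the \emph{gaps of generation $m$}; their lengths lie in $[r_m/4,r_m/2]$. Let $\cI$ consist of all the gaps, together with $(-1,0)$ and $(\lambda_{m_0},1)$.

The measures $\lambda_m^{-1}\mathbf 1_{E_m}dx$ converge to a probability measure $\nu$ on $E$, which gives mass $r_{m+1}/\lambda_m$ to each cell in $E_m$. For $r_{m+1}\le r\le r_m$, an interval of length $2r$ therefore has mass at most $Cr/\lambda_m\le Cr\psi(r)$. The product of $\nu$ with Lebesgue measure shows that $(E\times\{0\}\times\R^{n-2})\cap B_1$ has positive $\cH^{n-1,\psi}$ measure. It remains to construct $F$ and $b$.

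\smallskip
\emph{Step 2: the function $F$.} Let $G_m(x)=\lambda_m^{-1}\int_{E_m}(x-\xi)_+\,d\xi$. On each cell of length $r_m$, the measures $G_m''$ and $G_{m-1}''$ have the same mass and the same barycenter. Hence $|G_m-G_{m-1}|\le8^{m-1}r_m^2$. Put
\[
s_m=32^mr_m^2,\qquad\ell_m(x,t)=G_m(x)+2^{-m}t-\sum_{i>m}2^{-i}s_i.
\]
The sequence $s_m$ decreases to $0$, and
\[
\bigl|\ell_{m-1}-\ell_m-2^{-m}(t-s_m)\bigr|\le2^{-m-1}s_m.
\]
So for $t>0$, the supremum $\sup_{m\ge m_0}\ell_m(x,t)$ is attained, at an index $m$ with
\begin{equation}\label{eq:active}
t\ge s_{m+1}/2\ge r_{m+1}^2,\qquad\text{and}\qquad t\le2s_m\ \text{ if }m>m_0.
\end{equation}

Let $\Theta(t,z)=\max\{\Phi_{1/10}(t,z),4(t-1)\}$ for $t\le3$, and $\Theta(t,z)=4(t-1)$ for $t\ge2$. The two definitions agree for $2\le t\le3$. The function $\Theta$ is convex, Lipschitz and increasing in $t$, and it equals $\Phi_{1/10}$ for $t\le1$. Define
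\[
F=\sup_{m\ge m_0}\ell_m+\Phi_{1/10}+\sum_{m\ge m_0}2^m\lambda_m^{1/2}\Phi_{2^{-m}}+\sum_{i>m_0}\frac{2s_i}{i^2}\,\Theta\Bigl(\frac t{2s_i},z\Bigr).
\]
By \eqref{eq:lambda}, $F$ is Lipschitz. It is convex and nondecreasing in $t$, and it is independent of $z$ when $t=0$.

Let $b=i^4(s_i/\varrho)^{1/5}$ on the gaps of generation $i$, and $b=\varrho^{-1/5}$ outside $E_{m_0}$. By \eqref{eq:rho}, generation $i$ contributes at most $Ci^4(s_i/r_i^2)^{1/5}\lambda_{i-1}=Ci^42^i\lambda_{i-1}$ to $\int b$. Since $\lambda_i\le C4^{-i}$, the function $b$ is integrable.

\smallskip
\emph{Step 3: the determinant.} Take a point at which $F$ is twice differentiable, with $x\notin E$ and $t>\varrho(x)$. Let $m$ be a maximizing index. Since all summands of $F$ are convex, $D^2F$ dominates the block diagonal matrix formed from $G_m''(x)$ and the $(t,z)$-Hessian of any one of the other summands. We use \eqref{eq:Phi} in three cases.

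If $x\in E_m$, then $G_m''(x)=1/\lambda_m$. By \eqref{eq:active}, $t^{2^{1-m}}\ge2^{-8}$. So the summand containing $\Phi_{2^{-m}}$ has Hessian determinant at least $2^{-11}\lambda_m$.

If $x$ lies in a gap of generation $i\le m$, then $t\le2s_m\le2s_i$. The $i$th summand containing $\Theta$ has Hessian determinant at least $ci^{-4}(t/s_i)^{1/5}\ge c/b(x)$.

If $x\notin E_{m_0}$, then $\det D^2\Phi_{1/10}\ge c/b(x)$.

In all cases \eqref{eq:crit} holds, and Lemma~\ref{lem:cyl} completes the proof.
\end{proof}

\begin{proof}[Proof of the converse in Theorem~\ref{thm:tube}]
The hypothesis gives $\sum4^m\omega(r_m)<\infty$. This time let $\lambda_m$ be the least integer power of $2$ that is at least $\omega(r_m)+8^{-m}$, so that $\sum4^m\lambda_m<\infty$. For a large $m_0$, place consecutive intervals $I_m=(a_m,a_{m+1})$ of length $\lambda_m$, $m\ge m_0$, inside $(0,1/2)$. Divide $I_m$ into open cells of length $r_{m+1}$. Let $\cI$ consist of these cells and the two remaining intervals of $(-1,1)$. Define
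\[
\varrho_m(x)=(x-a_m)(a_{m+1}-x),\qquad
F=\Phi_{1/10}+x^2+\max\Bigl\{3t,\ \sup_{m\ge m_0}\bigl(\varrho_m(x)+\Phi_{2^{-m}}\bigr)\Bigr\}.
\]
Since $x^2+\varrho_m$ is affine, $F$ is convex. It is also Lipschitz, increasing in $t$, and independent of $z$ when $t=0$.

Let $x\in I_m$ and $t>\varrho(x)$. If $3t<\varrho_m(x)$, the $m$th entry realizes the maximum, and its $(t,z)$-Hessian has determinant at least $c4^{-m}\varrho^{2^{1-m}}$. Otherwise $\det D^2\Phi_{1/10}\ge c\varrho_m^{1/5}$. So \eqref{eq:crit} holds with
\[
b=4^m\varrho^{-2^{1-m}}+\varrho_m^{-1/5}\ \text{ on }I_m,\qquad b=\varrho^{-1/5}\ \text{ elsewhere}.
\]
Since $r_{m+1}^{-2^{2-m}}=2^8$, the computation \eqref{eq:rho} gives $\int_{I_m}b\le C4^m\lambda_m+C\lambda_m^{3/5}$, which is summable. Thus Lemma~\ref{lem:cyl} applies.

Finally, let $r_{m+1}\le r\le r_m$. Every point of $I_m$ is within $r/2$ of $E\cap[0,1/2]$. Therefore
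\[
|\cN_r(\Sing(u)\cap\ol B_{3/4})|\ge cr\lambda_m\ge cr\omega(r).\qedhere
\]
\end{proof}

\section{Further directions}\label{sec:further}

\subsection{Finer information on the H\"older strata}

For $\alpha>0$, our examples approach the dimension $n-\kappa(\alpha)$. We have not shown that this dimension is attained, nor found the exact gauge. For $\alpha>1-2/k$, the bound $n-1-\alpha$ remains valid but is not claimed to be optimal. The regularity theorems of \cite{Lyu,JLZ} assume H\"older control on an open set, and we do not know whether the pointwise stratum of a nonconvex solution must be empty in that range.

\subsection{Variable right-hand sides}

We have treated only the constant right-hand side. The proof of Proposition~\ref{prop:energy} never differentiates the equation. Regularity of the right-hand side would matter in the approximation scheme, in the Lipschitz bound, and above all in Lemma~\ref{lem:Z}. It is natural to ask whether the techniques of \cite{Lyu,JLZ} supply these inputs for positive H\"older densities.

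\end{document}
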